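\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=.9in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\dot{W}^{1,p}(\Omega)}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Traces in arbitrary domains]{Traces for Homogeneous Sobolev Spaces in Arbitrary Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be any domain in $\R^N$ and let $1<p<\infty$. We construct an explicit measure $J$ such that a boundary function is the trace of a function in $\W$ if and only if its Gagliardo double integral with respect to $J$ is finite. The trace has a bounded linear right inverse given by a probability kernel, and all constants depend only on $N$ and $p$. For unrestricted domains, descriptions of the trace space were known for $p=2$ and for $p>N$. We also characterize the traces of $\dot W^{m,p}(\Omega)$ for all $m$ under a thickness condition, which holds in every domain when $p>N$ and in every simply connected planar domain. For traces on a part of the boundary we prove a dichotomy: bounded linear liftings exist in all domains if and only if $N=2$ or $p=2$. The results give solvability criteria for the Dirichlet and Neumann problems for the $p$-Laplacian.
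\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

Let $\Omega\subsetneq\R^N$, $N\ge2$, be a domain, and let $\dot W^{m,p}(\Omega)$ be the space of locally integrable functions with $\nabla^mu\in L^p(\Omega)$. The trace problem asks which boundary data these functions attain, and whether the data can be lifted to $\Omega$ by a bounded linear operator. We solve this problem for $m=1$, in every domain and for every $1<p<\infty$.

In a bounded Lipschitz domain the answer is due to Gagliardo \cite{Ga}: the least value of $\int_\Omega|\nabla u|^p$ among functions with trace $f$ is comparable to
\begin{equation}\label{gagliardo}
\int_{\partial\Omega}\int_{\partial\Omega}\frac{|f(\xi)-f(\zeta)|^p}{|\xi-\zeta|^{N+p-2}}\,d\mathcal H^{N-1}(\xi)\,d\mathcal H^{N-1}(\zeta).
\end{equation}
Strichartz \cite{St} and Leoni and Tice \cite{LT} found that the kernel changes in a strip-like domain. Two points of one boundary component interact only up to a distance comparable to the width of the strip, and a new term couples the two components. Cusps lead to other kernels \cite{MP}. Further classes of domains and spaces are treated in \cite{CCRT,Gau,Ma,Se}. Each of these theorems is fitted to a particular geometry, and one would like to know whether a formula of the type \eqref{gagliardo} exists in every domain.

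Two cases of the problem have been settled without assumptions on $\Omega$. For $p=2$, Doob \cite{Do} extended the formula of Douglas to the Martin boundary, and the harmonic extension is a linear lifting. For $p>N$, where Sobolev functions are continuous, Shvartsman \cite{Sh} described the traces by means of a subhyperbolic metric. For $1<p\le N$ with $p\ne2$, neither a description nor the existence of a linear lifting seems to have been known.

There is also a large literature on restrictions to closed sets of functions defined on all of $\R^N$; see \cite{Ch,FIL,JW,PS,Ty}. That is a different problem. As shown in \cite{LT}, even a flat strip has traces that are not restrictions of functions in $\dot W^{1,p}(\R^N)$. A general domain has no extension operator, no Poincar\'e inequality and no volume doubling, and nearby boundary points may be almost unrelated when seen from the inside.

\subsection{Main results and discussion}

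The example of a slit shows that boundary values depend on how the boundary is approached. Following Fuglede \cite{Fu} and Ohtsuka \cite{Oh}, we therefore take limits along curves. Fix $1<p<\infty$.

\begin{definition}
Let $\Gamma$ be the set of locally rectifiable curves $\gamma:[0,1)\to\Omega$ that converge to a point $\gamma(1)\in\partial\Omega\cup\{\infty\}$. Let $\Gamma_D$ consist of those with $\gamma(1)\in D$. A \emph{density} is a Borel function $g:\R^N\to[0,\infty]$ in $L^p$. A family of curves is \emph{negligible} if, for some density $g$, all its members have infinite \emph{$g$-length} $\int_\gamma g\,ds$.

A \emph{boundary function} is a function of the form
\[
f(\gamma)=\lim_{t\to1}F(\gamma(t)),
\]
where $F:\Omega\to\R$ is any Borel function for which the limit exists and is finite for almost every $\gamma\in\Gamma$, that is, outside a negligible family. Boundary functions that agree almost everywhere are identified.
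\end{definition}

No differentiability is asked of $F$. For instance, if $\Omega$ is bounded, then every $f\in C(\partial\Omega)$ defines the boundary function $\gamma\mapsto f(\gamma(1))$. Every $u\in\W$ has a limit $\Tr u(\gamma)$ along almost every curve; see Section \ref{s:bf}. If $\Gamma$ itself is negligible there are no boundary values to discuss, and we exclude this case.

In Section \ref{s:measures} we construct, from $\Omega$ and $p$ alone, a measure $J$ on $\Gamma\times\Gamma$ and probability measures $\omega_x$, $x\in\Omega$, on $\Gamma$. They have the form
\begin{equation}\label{J}
J=\sum_{Q,R}J_{QR}\,\mu_Q\otimes\mu_R,\qquad \omega_x=\sum_Q\pi_Q(x)\,\mu_Q .
\end{equation}
Here $\mu_Q$ is the law of a random polygonal curve that starts in the dyadic cube $Q$ and is stopped when it leaves $\Omega$; one further index accounts for the point at infinity. The coefficients are explicit functions of the dyadic capacities of $\R^N\setminus\Omega$. We set
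\[
|f|_J^p=\int_\Gamma\int_\Gamma|f(\gamma)-f(\gamma')|^p\,dJ(\gamma,\gamma').
\]

\begin{theorem}\label{t:trace}
Let $\Omega\subsetneq\R^N$ be a domain and let $1<p<\infty$. Then the following hold.
\begin{enumerate}
\item The measures $\mu_Q$ vanish on negligible families.
\item There is a constant $C=C(N,p)$ such that $|\Tr u|_J\le C\|\nabla u\|_{L^p(\Omega)}$ for all $u\in\W$.
\item If $\Omega$ is bounded, the kernel of $\Tr$ is $W^{1,p}_0(\Omega)$.
\end{enumerate}
\end{theorem}

The corresponding lifting theorem is the following.

\begin{theorem}\label{t:lift}
Let $\Omega\subsetneq\R^N$ be a domain, let $1<p<\infty$, and let $f$ be a boundary function with $|f|_J<\infty$. Then the integral
\[
Hf(x)=\int_\Gamma f\,d\omega_x
\]
converges absolutely for almost every $x\in\Omega$, and
\[
Hf\in\W,\qquad \Tr Hf=f,\qquad \|\nabla Hf\|_{L^p(\Omega)}\le C(N,p)\,|f|_J .
\]
\end{theorem}

Thus a boundary function is a trace exactly when $|f|_J<\infty$. The lifting is linear and obeys the maximum principle. For continuous data on the boundary of a bounded domain, $|f|_J^p$ is a double integral over $\partial\Omega\times\partial\Omega$, as in \eqref{gagliardo}.

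Next we consider higher order spaces. Write $d(x)=\dist(x,\partial\Omega)$, and let $\mathcal H^s_\infty(S)$ be the infimum of $\sum\ell(P_i)^s$ over all covers of $S$ by cubes $P_i$ of side $\ell(P_i)$. We assume that for some $s\ge0$ with $s>N-p$ and some $A\ge1$,
\begin{equation}\label{thick}
\mathcal H^s_\infty\big(B(x,2d(x))\setminus\Omega\big)\ge A^{-1}d(x)^s\quad\text{for all }x\in\Omega .
\end{equation}
This is a form of the uniform fatness of Lewis \cite{Le}. It holds in every domain when $p>N$, with $s=0$. For all $p>1$ it holds in every simply connected planar domain, with $s=1$, and between two Lipschitz graphs, with $s=N$.

A \emph{boundary jet} is a family $f=(f_\alpha)_{|\alpha|<m}$ of boundary functions on $\Gamma_{\partial\Omega}$; here no limits are required along curves that tend to infinity. We put
\[
T_\gamma f(x)=\sum_{|\alpha|<m}f_\alpha(\gamma)\frac{(x-\gamma(1))^\alpha}{\alpha!},\qquad
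|f|_m^p=\sum_{Q\sim R}\ell(Q)^{N-mp}\iint\max_Q|T_\gamma f-T_{\gamma'}f|^p\,d\mu_Q(\gamma)\,d\mu_R(\gamma').
\]
The sum runs over pairs of equal or touching Whitney cubes of $\Omega$, and the measures $\mu_Q$ are defined in Section \ref{s:higher}.

\begin{theorem}\label{t:higher}
Let $m\ge1$ and $1<p<\infty$, and assume \eqref{thick}. There is $C=C(N,m,p,s,A)$ such that the following hold.
\begin{enumerate}
\item For $u\in\dot W^{m,p}(\Omega)$, the limits of the derivatives $\partial^\alpha u$, $|\alpha|<m$, form a boundary jet $\Tr_mu$, and $|\Tr_mu|_m\le C\|\nabla^mu\|_{L^p(\Omega)}$.
\item If $f$ is a boundary jet with $|f|_m<\infty$, there is $u\in\dot W^{m,p}(\Omega)$, depending linearly on $f$, with $\Tr_mu=f$ and $\|\nabla^mu\|_{L^p(\Omega)}\le C|f|_m$.
\end{enumerate}
\end{theorem}

We have not removed \eqref{thick} when $m\ge2$ and $p\le N$. We do not treat $p=1$, for which the first order trace has no bounded linear right inverse even in a half-space \cite{Pe}.

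Mixed boundary value problems require the trace $\Tr_Du=(\Tr u)|_{\Gamma_D}$ on a subset $D\subset\partial\Omega$. We give its range the quotient seminorm. The next result shows that Theorem \ref{t:lift} depends on the use of the whole boundary, except in the plane or when $p=2$.

\begin{theorem}\label{t:part}
Let $N\ge2$ and $1<p<\infty$. The operator $\Tr_D$ on $\W$ has a bounded linear right inverse for every domain $\Omega\subsetneq\R^N$ and every $D\subset\partial\Omega$ if and only if $N=2$ or $p=2$.
\end{theorem}

Our last main result says exactly when the Dirichlet principle applies.

\begin{theorem}\label{t:dirichlet}
Let $\Omega\subsetneq\R^N$ be a domain, let $1<p<\infty$, and let $f$ be a boundary function. The problem
\[
\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0\ \text{ in }\Omega,\qquad \Tr u=f
\]
has a weak solution in $\W$ if and only if $|f|_J<\infty$. In that case the solution of least energy satisfies $C^{-1}|f|_J\le\|\nabla u\|_{L^p(\Omega)}\le C|f|_J$ with $C=C(N,p)$.
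\end{theorem}

The proofs of Theorems \ref{t:trace} and \ref{t:lift} rest on an alternative that holds in each cube. If the complement of $\Omega$ has small capacity near the cube, then most points of the cube see each other along segments in $\Omega$. This replaces the Poincar\'e inequality. If the capacity is large, then a random curve reaches the boundary at a small cost in energy. Obstacles on the way do no harm, since they too belong to the boundary. To sample $\omega_x$ we run through the cubes around $x$ from small to large, stop at a rate given by the terms of the Wiener series, and send a random curve to the boundary. We always stop before visibility is lost.

Several ingredients are known. Dyadic potentials and the Kellogg property go back to Hedberg and Wolff \cite{HW}; for capacities and Wiener tests on trees see \cite{ARSW,CL}. Hardy inequalities on trees were used to construct linear extensions by Fefferman and Klartag \cite{FK}, and capacitary Hardy weights characterize vanishing traces in recent work of Hara \cite{Ha}. Random curves are used in the spirit of Semmes \cite{Sem}. Theorem \ref{t:part} uses a minimax argument of Maurey's type \cite{Mau} to reduce linear extension to Lipschitz extension. Such a link appears for cut sparsifiers of graphs in \cite{MM}.

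\subsection{Plan of paper}

Section \ref{s:prelim} collects facts about curves and random segments. In Section \ref{s:measures} we construct the measures \eqref{J}. Theorems \ref{t:trace}, \ref{t:lift} and \ref{t:higher} are proved in Section \ref{s:traces}, and Theorem \ref{t:part} in Section \ref{s:part}. Section \ref{s:app} contains the applications.

\section{Preliminaries}\label{s:prelim}

\subsection{Notational conventions}

\emph{Constants and sets:} We write $p'=p/(p-1)$ and $E=\R^N\setminus\Omega$. Unless stated otherwise, $C$ depends only on $N$ and $p$. Functions such as $|\nabla u|$ are extended by zero to $E$.

\emph{Cubes:} Cubes are closed, with sides parallel to the axes, and $tQ$ is the concentric dilate of $Q$. The dyadic cubes of side $2^k$ form the set $\D_k$, and $\D=\bigcup_k\D_k$. The parent of $Q\in\D$ is $\hat Q$, and $w_Q=\ell(Q)^{N-p}$. For $x\in\R^N$, let $P_k(x)\in\D_k$ be the cube whose half-open version contains $x$.

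\emph{Probability:} For a random variable $X$ we write $\|X\|_p=(\mathbf E|X|^p)^{1/p}$. Random curves are polygonal, and measurability refers to their vertices.

\emph{A summation inequality:} Comparison with an integral gives, for $t_i\ge0$ and $\beta>0$,
\begin{equation}\label{expsum}
\sum_{i\ge0}t_i\,e^{-\beta(t_0+\dots+t_i)}\le1/\beta .
\end{equation}

\subsection{Boundary functions}\label{s:bf}

A countable union of negligible families is negligible. We use Fuglede's theorem in the following form \cite{Fu,Oh}. Each $u\in W^{1,p}_{\rm loc}(\Omega)$ has a Borel representative and a density $g_0$ such that $u$ is absolutely continuous, and obeys the chain rule, along every compact rectifiable curve in $\Omega$ of finite $g_0$-length. Two such representatives agree along almost every curve, and a continuous representative has this property. We always use such representatives. If $u\in\W$, then $\Tr u(\gamma)$ exists whenever $\gamma$ has finite $(|\nabla u|+g_0)$-length.

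For a density $g$, let $d_g(x,y)$ be the infimum of the $g$-lengths of the rectifiable curves that join $x$ to $y$ in $\Omega$. Taking limits as $t\to1$, we extend this pseudometric to curves in $\Gamma$ of finite $g$-length. If $g=|\nabla u|+tg_0$ with $t>0$, then
\begin{equation}\label{upper}
|\Tr u(\gamma)-\Tr u(\gamma')|\le d_g(\gamma,\gamma').
\end{equation}
All our estimates for $d_g$ come from Borel majorants, so its integrals may be read as upper integrals.

\begin{lemma}\label{l:cont}
Let $g\ge e^{-|x|}$ be a density. Suppose that $F$ has a finite limit $f(\gamma)$ along each $\gamma\in\Gamma_D$ of finite $g$-length. Then $f$ is continuous on these curves with respect to $d_g$.
\end{lemma}

\begin{proof}
Fix such a curve $\gamma$. It suffices to show that $F(x_n)\to f(\gamma)$ whenever $x_n\in\Omega$ and $d_g(\gamma,x_n)<2^{-n}$. Choose $t_n\uparrow1$ with $d_g(\gamma(t_n),x_n)<2^{-n}$. At time $t_n$, insert in $\gamma$ a loop through $x_n$ of $g$-length less than $2^{1-n}$. The new curve has finite $g$-length. It converges to $\gamma(1)$, because $g$ is bounded below on bounded sets. Hence $F$ has a limit along it, and this limit equals both $f(\gamma)$ and $\lim F(x_n)$.
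\end{proof}

\begin{lemma}\label{l:closed}
Suppose that $\Gamma_D$ is not negligible. Let $u_n\in\W$ be such that $\nabla u_n$ converges in $L^p$ and $\Tr u_n$ converges to a finite limit $f$ almost everywhere on $\Gamma_D$. Then a subsequence converges in $W^{1,p}_{\rm loc}(\Omega)$ to some $u\in\W$ with $\Tr u=f$ on $\Gamma_D$.
\end{lemma}

\begin{proof}
Since $\Omega$ is connected, there are constants $t_n$ such that $v_n=u_n-t_n$ converges in $W^{1,p}_{\rm loc}(\Omega)$ to some $v\in\W$. Exhaust $\Omega$ by open sets $\Omega_n\Subset\Omega$. After passing to a subsequence of $(v_n)$,
\[
\sum_n\big(|\nabla(v_n-v)|+|v_n-v|\one_{\Omega_n}\big)\in L^p .
\]
For almost every $\gamma$ it follows that $\int_\gamma|\nabla(v_n-v)|\,ds\to0$ and that $v_n\to v$ in $L^1$ on compact subarcs. So $v_n\to v$ uniformly on $\gamma$, and $\Tr v_n\to\Tr v$ almost everywhere. As $\Gamma_D$ is not negligible, $t_n$ has a finite limit $t$. Take $u=v+t$.
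\end{proof}

\subsection{Random segments}

The first estimate below is a weak form of the smoothing property of the X-ray transform \cite{Dr}. It is important that $r<p$.

\begin{lemma}\label{l:segment}
There is $r=r(N,p)\in(1,p)$ with the following property. Let $(y,z)$ be a random pair of points of a cube $U$, with joint probability density at most $A|U|^{-2}$. Then for every density $g$ and every cube $P$,
\[
\Big\|\int_{[y,z]}g\,ds\Big\|_p\le CA\,\ell(U)\Big(\frac1{|U|}\int_Ug^r\Big)^{1/r},\qquad
\mathbf P\big([y,z]\cap P\ne\emptyset\big)\le CA\Big(\frac{\ell(P)}{\ell(U)}\Big)^{N-1}.
\]
\end{lemma}

\begin{proof}
We may assume that $\ell(U)=1$ and that $y,z$ are independent and uniform. Put $x_t=(1-t)y+tz$ and $Xg=\int_0^1g(x_t)\,dt$. The law of $x_t$ is at most $2^N$ times Lebesgue measure, and the map $(y,z)\mapsto(x_s,x_t)$ has Jacobian $|t-s|^N$. For a Borel set $S\subset U$ this gives
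\[
\mathbf E X\one_S\le2^N|S|,\qquad
\mathbf E(X\one_S)^2\le\int_0^1\!\!\int_0^1\min\{2^N|S|,\,|t-s|^{-N}|S|^2\}\,ds\,dt\le C|S|^{1+\frac1{N+1}} .
\]
Using H\"older's inequality if $p<2$, and $X\one_S\le1$ if $p\ge2$, we get $\|X\one_S\|_p\le C|S|^{1/r_0}$ for some $r_0\in(1,p)$. For $r_0<r<p$,
\[
\|Xg\|_p\le C\int_0^\infty|U\cap\{g>t\}|^{1/r_0}\,dt\le C\|g\|_{L^r(U)} .
\]
If $\ell(P)\le1$ and the segment meets $P$, then $X\one_{3P}\ge\ell(P)$. The second estimate follows from Chebyshev's inequality.
\end{proof}

Given a density $g$ and $P\in\D$, we define
\[
G_P=\sup_{U\supset P}\Big(\frac1{|U|}\int_Ug^r\Big)^{1/r},\qquad a_P=\ell(P)(G_P-G_{\hat P})\ge0,
\]
where $U$ ranges over cubes. Let $g^*=(M g^r)^{1/r}$, where $M$ is the uncentered maximal operator over cubes. Then $\|g^*\|_{L^p}\le C\|g\|_{L^p}$, and
\begin{equation}\label{G}
G_P\le\min\big\{\inf_Pg^*,\ |P|^{-1/p}\|g\|_{L^p}\big\}.
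\end{equation}
Moreover $G_P$ and $G_{P'}$ are comparable when $P$ and $P'$ have comparable sides and lie within a bounded number of side lengths of each other. Telescoping gives
\begin{equation}\label{a}
\sum_k2^{-k}a_{P_k(x)}\le g^*(x),\qquad\text{and hence}\qquad\sum_{P\in\D}w_Pa_P^p\le C\|g\|_{L^p}^p .
\end{equation}
Finally, if $P_0\supset P_1\supset\cdots$ is a finite or infinite sequence in which each cube is a child of the preceding one, then summation by parts gives
\begin{equation}\label{abel}
\sum_i\ell(P_i)G_{P_i}\le2\ell(P_0)G_{P_0}+2\sum_{i\ge1}a_{P_i}.
\end{equation}

\section{The boundary measures}\label{s:measures}

\subsection{Dyadic capacities}

A \emph{branch} of $Q\in\D$ is a sequence $Q=P_0\supset P_1\supset\cdots$ of cubes that meet $E$, each a child of the preceding one. It shrinks to a point of $E$. Call nonnegative numbers $(\alpha_P)_{P\subset Q}$ \emph{admissible} if $\sum_i\alpha_{P_i}\ge1$ on every branch of $Q$. Define
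\[
c_Q=\inf\Big\{\sum_{P\subset Q}w_P\alpha_P^p:\alpha\text{ admissible}\Big\},\qquad
\theta_Q=\Big(\frac{c_Q}{w_Q}\Big)^{\frac1{p-1}},\qquad
\Theta(P,Q)=\sum_{P\subset P'\subset Q}\theta_{P'} .
\]
The numbers $\theta_Q$ are the terms of a dyadic Wiener series. Testing with $\alpha_P=(1-2^{-p'})(\ell(P)/\ell(Q))^{p'}$ shows that $\theta_Q\le1-2^{-p'}$.

Let $\sigma_Q$ be the sum of $c_P$ over the children $P$ of $Q$. Fixing $\alpha_Q=t$ and optimizing below each child, we find that $c_Q=\min_{0\le t\le1}\big(w_Qt^p+(1-t)^p\sigma_Q\big)$. The minimum is attained at $t=\theta_Q$, so
\begin{equation}\label{rec}
c_Q=w_Q\theta_Q^p+(1-\theta_Q)^p\sigma_Q=(1-\theta_Q)^{p-1}\sigma_Q .
\end{equation}
Equivalently,
\begin{equation}\label{super}
2^{-N}\sum_{\hat P=Q}\theta_P^{p-1}=2^{-p}(1-\theta_Q)^{1-p}\,\theta_Q^{p-1},\qquad\text{where}\quad2^{-p}\le2^{-p}(1-\theta_Q)^{1-p}\le1 .
\end{equation}

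\begin{lemma}\label{l:cap}
The following hold.
\begin{enumerate}
\item If $s>N-p$, then $\mathcal H^s_\infty(E\cap Q)\le C(N,p,s)\,\theta_Q^{p-1}\ell(Q)^s$.
\item For almost every $\gamma\in\Gamma_{\partial\Omega}$, each branch that shrinks to $\gamma(1)$ has $\sum_i\theta_{P_i}=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first item let $\ell(Q)=1$ and $\beta=(s-N+p)/p$, and let $\alpha$ be admissible. Every branch contains a cube with $\alpha_P\ge(1-2^{-\beta})\ell(P)^\beta$. These cubes cover $E\cap Q$ and satisfy $\ell(P)^s\le Cw_P\alpha_P^p$.

For the second item fix $Q$, and put $S_P=\prod_{P\subsetneq P'\subset Q}(1-\theta_{P'})$ and $\alpha_P=\theta_PS_P$. Let $\alpha^n$ equal $\alpha$ on the cubes of depth less than $n$ in $Q$. On the subcubes of each cube $P$ of depth $n$, let it be $S_P$ times a nearly optimal admissible family for $P$. Along a branch $\sum_{i<n}\alpha_{P_i}+S_{P_n}=1$, so $\alpha^n$ is admissible. By iteration of \eqref{rec} we can make $(\alpha^n)$ a minimizing sequence for $c_Q$.

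The admissible families form a convex set in the uniformly convex space $\ell^p(w)$. Hence $\alpha^n$ converges in norm, and its part of depth at least $n$ tends to zero in norm. On a branch with $\sum\theta_{P_i}<\infty$, these parts have sums at least $\inf_nS_{P_n}>0$. Adding a subsequence of them, we obtain $\beta\in\ell^p(w)$ whose sum is infinite on every such branch.

The function $g=\sup_P\beta_P\ell(P)^{-1}\one_{3P}$ is a density. Suppose that such a branch shrinks to $\xi=\gamma(1)$. For large $i$ the curve crosses the shell $\{\ell(P_i)/2<|x-\xi|<\ell(P_i)\}\subset3P_i$. The shells are disjoint, so $\gamma$ has infinite $g$-length. There are countably many $Q$, and the claim follows.
\end{proof}

If $c_Q>0$, let $\nu_Q$ be the law of the random branch of $Q$ that moves from a cube $P'$ to its child $P$ with probability $c_P/\sigma_{P'}$. Write $\nu_Q(P)$ for the probability that it visits $P$. By \eqref{rec},
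\[
c_Q\nu_Q(P)=c_P\prod_{P\subsetneq P'\subset Q}(1-\theta_{P'})^{p-1}.
\]
Put $\lambda=1+(p-1)2^{p'}$. Since $\theta\le-\log(1-\theta)\le2^{p'}\theta$ for $0\le\theta\le1-2^{-p'}$, we have
\begin{equation}\label{flow}
c_P\,e^{-(\lambda-1)\Theta(P,Q)}\le c_Q\nu_Q(P)\le Cc_P\,e^{-(p-1)\Theta(P,Q)} .
\end{equation}

\begin{lemma}\label{l:hardy}
For all nonnegative numbers $\alpha_P$ we have
\begin{equation}\label{down}
\sum_{Q:\,c_Q>0}c_Q\theta_Q\int\Big(\sum_i\alpha_{P_i}\Big)^pd\nu_Q\le C\sum_Pw_P\alpha_P^p .
\end{equation}
For every $Q\in\D$ we have
\begin{equation}\label{up}
\sum_{P\subset Q}c_P\theta_P\,e^{-\lambda\Theta(P,Q)}\le c_Q .
\end{equation}
\end{lemma}

\begin{proof}
H\"older's inequality and \eqref{expsum} give
\[
\Big(\sum_i\alpha_{P_i}\Big)^p\le C\sum_i\alpha_{P_i}^p\theta_{P_i}^{1-p}e^{(p-1)\Theta(P_i,Q)/2}.
\]
By \eqref{flow} and the identity $c_P\theta_P^{1-p}=w_P$, the left side of \eqref{down} is at most
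\[
C\sum_Pw_P\alpha_P^p\sum_{Q\supset P}\theta_Qe^{-(p-1)\Theta(P,Q)/2}.
\]
The inner sum is bounded by \eqref{expsum}.

If $c_Q=0$, both sides of \eqref{up} vanish. Otherwise, by \eqref{flow} and \eqref{expsum}, its left side is at most $c_Q\int\sum_i\theta_{P_i}e^{-\Theta(P_i,Q)}d\nu_Q\le c_Q$.
\end{proof}

We now turn branches into curves. Suppose that $Q$ and $Q^\dagger\subset AQ$ are dyadic cubes of the same size, that $c_{Q^\dagger}>0$, and that $K_Q\subset Q\cap\Omega$ has measure at least $|Q|/2$. Choose a branch $(P_i)$ with law $\nu_{Q^\dagger}$. Then choose, independently and uniformly, points $z\in K_Q$ and $z_i\in P_i$. The polygonal curve through $z,z_0,z_1,\dots$ stays in $AQ$ and converges to a point of $E$. Stopping it at its first point in $E$ gives a random curve $\gamma_Q\in\Gamma_{\partial\Omega}$. We call $\gamma_Q$ the \emph{descent} from $K_Q$ through $Q^\dagger$ and denote its law by $\mu_Q$. For a density $g$ put
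\[
b_Q=\Big\|\int_{\gamma_Q}g\,ds\Big\|_p+\ell(Q)G_Q .
\]

\begin{lemma}\label{l:descent}
For any set of cubes $Q$ equipped with descents, all with the same $A$,
\[
\sum_Qw_Q\theta_{Q^\dagger}^p\,b_Q^p\le C(N,p,A)\Big(\|g\|_{L^p}^p+\sum_Q|Q|G_Q^p\Big).
\]
\end{lemma}

\begin{proof}
Condition on the branch. By Minkowski's inequality, Lemma \ref{l:segment} and \eqref{abel}, the $g$-length of $\gamma_Q$ has conditional $L^p$ norm at most $C\ell(Q)G_Q+C\sum_ia_{P_i}$. We have $w_Q\theta_{Q^\dagger}^p=c_{Q^\dagger}\theta_{Q^\dagger}$, and each cube is $Q^\dagger$ for boundedly many $Q$. Now apply \eqref{down} and \eqref{a}.
\end{proof}

\subsection{Clear cubes}

Fix a small $\varepsilon=\varepsilon(N,p)>0$, to be specified in the next proof, such that $\Lambda:=2^{p'}/\varepsilon\ge8\lambda$. Put $\tau_P=\min\{1,\Lambda\theta_P\}$.

\begin{definition}
Let $P,Q\in\D$.
\begin{enumerate}
\item $P$ is \emph{marked} if $\tau_P>0$ and $\tau_P/\ell(P)\ge\tau_{P'}/\ell(P')$ for all dyadic $P'\supset P$. In particular, $P$ is marked if $\tau_P=1$.
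\item $\kappa_Q$ is the maximum of $\tau_P$ over the marked cubes $P\subset17Q$ of side $\ell(Q)$, and $Q^\dagger$ is a cube at which it is attained. If there is no such cube, $\kappa_Q=0$.
\item $Q$ is \emph{clear} if $\theta_P\le\varepsilon$ for all dyadic $P\subset5Q$ of side $\ell(Q)$. Its \emph{core} is
\[
K_Q=\big\{z\in Q:\ |\{y\in5Q:[z,y]\not\subset\Omega\}|\le|Q|/4\big\}\subset\Omega .
\]
\item $\A$ is the set of clear cubes $Q$ with $\kappa_Q>0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{l:clear}
If $\varepsilon$ is small enough, the following hold.
\begin{enumerate}
\item If $Q$ is clear, then $|K_Q|\ge|Q|/2$.
\item For measurable $h\ge0$ and numbers $x_Q\ge0$,
\[
\sum_{Q\in\A}|Q|\inf_Qh\le C\int h,\qquad
\Big\|\sum_{Q\in\A}x_Q\one_{3Q}\Big\|_{L^p}^p\le C\sum_{Q\in\A}|Q|x_Q^p .
\]
\item If $P_0\subset\dots\subset P_n$ with $P_{i+1}=\hat P_i$, then $\sum_{i\le n}\tau_{P_i}\le1+2\sum\{\tau_{P_i}:i\le n,\ P_i\text{ marked}\}$.
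\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1 -- Visibility:} By Lemma \ref{l:cap} with $s=N-1$ and Lemma \ref{l:segment}, the pairs $(z,y)\in5Q\times5Q$ with $[z,y]\cap E\ne\emptyset$ have measure at most $C\varepsilon^{p-1}|Q|^2\le|Q|^2/8$. Chebyshev's inequality gives the first item.

\textbf{Step 2 -- Packing:} Let $Q$ be clear, and define $\theta_*$ by $(1-\theta_*)^{1-p}=3/2$. By \eqref{super}, $\theta^{p-1}$ is a dyadic supermartingale. Hence the subcubes of $Q$ with $\theta_P>\theta_*$ cover a set $U_0$ with $|U_0|\le(\varepsilon/\theta_*)^{p-1}|Q|$.

Put $y_P=(\theta_P/\ell(P))^{p-1}$. If $\theta_P\le\theta_*$, then \eqref{super} shows that the mean of $y$ over the children of $P$ is at most $\frac34y_P$. So the subcubes of depth $i$ that are not contained in $U_0$ satisfy $\sum y_P|P|\le(\frac34)^iy_Q|Q|$. Since $\tau_P\le\Lambda\theta_P$ and $\tau_Q\ge\theta_Q/\varepsilon$, a marked subcube has $y_P\ge2^{-p}y_Q$. If $y_Q=0$ there are no marked subcubes. Therefore the union $U$ of the marked subcubes of depth at least $j$ satisfies
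\[
|U|\le\big((\varepsilon/\theta_*)^{p-1}+2^{p+2}(3/4)^j\big)|Q|\le17^{-N}2^{-N-1}|Q|,
\]
once $\varepsilon$ is small and $j=j(N,p)\ge6$ is large.

Suppose that $R\in\A$ meets $\frac12Q$ and $\ell(R)\le2^{-j}\ell(Q)$. Then $R^\dagger\subset Q$, so $R^\dagger\subset U$, and also $R\subset17R^\dagger$. These cubes $R$ therefore cover a set of measure at most $17^N|U|$. Removing them from $\frac12Q$ leaves a set $A_Q$ with $|A_Q|\ge2^{-N-1}|Q|$. No point lies in more than $j$ of the sets $A_Q$, $Q\in\A$. This proves the first inequality of the second item. The other follows by duality, from the bound $\int h\sum x_Q\one_{3Q}\le C\sum x_Q|Q|\inf_QMh$ and the first inequality applied to $(Mh)^{p'}$.

\textbf{Step 3 -- Marked cubes:} Continue the sequence $(P_i)$ upwards. If $\tau_{P_i}>0$, choose $j\ge i$ that maximizes $2^{-j}\tau_{P_j}$. Then $P_j$ is marked and $\tau_{P_i}\le2^{i-j}\tau_{P_j}$. The indices $i\le n$ with $j>n$ contribute at most $1$. Those with a given $j\le n$ contribute at most $2\tau_{P_j}$.
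\end{proof}

The cores of neighbouring clear cubes can be joined inside $\Omega$. Let $Q,R$ be clear, with $\ell(Q)\le\ell(R)\le2\ell(Q)$ and $3Q\cap3R\ne\emptyset$. Let $U$ be a cube of side $2\ell(Q)$ centered in $3Q\cap3R$, so that $U\subset5Q\cap5R$. For any $z\in K_Q$ and $z'\in K_R$, the points $y\in U$ with $[z,y]\cup[y,z']\subset\Omega$ fill at least half of $U$. We join $z$ to $z'$ through a uniformly chosen point $y$ of this kind.

Call a sequence of clear cubes $Q_i$ a \emph{ladder} if consecutive cubes are related in this way, in either order. Choose independent uniform points in their cores and join consecutive points as above. Lemma \ref{l:segment} applies to each segment, so the resulting random curve $\sigma$ in $\Omega$ satisfies
\begin{equation}\label{ladder}
\Big\|\int_\sigma g\,ds\Big\|_p\le C\sum_i\ell(Q_i)G_{Q_i}.
\end{equation}

\subsection{The measures $\omega_x$ and $J$}

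Choose smooth functions with $\one_Q\le\phi_Q\le\one_{3Q}$ and $|\nabla\phi_Q|\le C/\ell(Q)$, and put $\psi_Q=\kappa_Q\phi_Q$. Order $\D$ by increasing side, and lexicographically within each $\D_k$. Add a last element $\infty$, with $\psi_\infty=\kappa_\infty=1$ and $\ell(\infty)=\infty$. On $\Omega$ define
\[
s_Q=\prod_{R\prec Q}(1-\psi_R),\qquad\pi_Q=\psi_Qs_Q\qquad(Q\in\D\cup\{\infty\}).
\]
If $\kappa_Q>0$ then $17Q$ meets $E$. So on a compact subset of $\Omega$ the functions $\psi_Q$ vanish for all small $Q$, and $\sum_Q|\nabla\psi_Q|$ converges uniformly there. Telescoping gives $\sum_Q\pi_Q=1$. We will use repeatedly that
\begin{equation}\label{kill}
\psi_{P_k(x)}(x)\ge\tau_P\quad\text{whenever }P\in\D_k\text{ is marked and }x\in15P .
\end{equation}

\begin{lemma}\label{l:pi}
The following hold.
\begin{enumerate}
\item If $x\in\Omega\cap3Q$ and $s_Q(x)>0$, then $Q$ is clear.
\item For almost every $\gamma\in\Gamma_{\partial\Omega}$, we have $\pi_Q(\gamma(t))\to0$ as $t\to1$ for all $Q\in\D\cup\{\infty\}$.
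\item If $p\ge N$, then $\Gamma_{\{\infty\}}$ is negligible and $\pi_\infty=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Q$ is not clear, some cube of the same size in $5Q$ has $\theta>\varepsilon$. By \eqref{super} it has a child $P$ with $\theta_P\ge2^{-p'}\varepsilon$, so $\tau_P=1$. Since $3Q\subset15P$, \eqref{kill} gives $s_Q=0$ on $3Q$. This proves the first item.

By Lemmas \ref{l:cap} and \ref{l:clear}, for almost every $\gamma\in\Gamma_{\partial\Omega}$ the marked cubes of a branch shrinking to $\gamma(1)$ have $\sum\tau_P=\infty$. By \eqref{kill}, $s_Q(x)\to0$ as $x\to\gamma(1)$. This proves the second item.

Let $p\ge N$. The density $((2+|x|)\log(2+|x|))^{-1}$ shows that $\Gamma_{\{\infty\}}$ is negligible. Since $\Gamma$ is not, Lemma \ref{l:cap} gives a cube with $c_P>0$. Let $P_i$ be its ancestors. If $\sum\theta_{P_i}<\infty$, then $\inf c_{P_i}>0$ by \eqref{rec}. But then $\theta_{P_i}^{p-1}=c_{P_i}\ell(P_i)^{p-N}$ does not tend to zero, a contradiction. So the series diverges, and Lemma \ref{l:clear} and \eqref{kill} give $\pi_\infty=0$.
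\end{proof}

Thus $\pi_Q=0$ unless $Q\in\A\cup\{\infty\}$. For $Q\in\A$, let $\gamma_Q$ be the descent from the core $K_Q$ through $Q^\dagger$.

If $\pi_\infty$ vanishes identically we discard the index $\infty$. Otherwise $p<N$, and we fix $x_0$ with $\pi_\infty(x_0)>0$. Then $(P_k(x_0))_{k\ge0}$ is a ladder. Let $\gamma_\infty$ be its random curve, and let $\mu_\infty$ be the law of $\gamma_\infty$. By Lemma \ref{l:segment} and the Borel--Cantelli lemma, $\gamma_\infty$ tends to infinity almost surely. By \eqref{ladder} and \eqref{G}, the $g$-length of its part beyond the $n$th cube has $L^p$ norm at most $C2^{n(1-N/p)}\|g\|_{L^p}$.

For $Q\in\A$ and $R\succ Q$ put
\[
\eta_Q=w_Q\kappa_Q^p,\qquad
q_{QR}=\sup\Big\{\frac{\pi_R(x)}{1-\psi_Q(x)}:x\in\Omega,\ 0<\psi_Q(x)<1\Big\},
\]
with $\sup\emptyset=0$. If $R\ne\infty$, let $P_{QR}$ be the dyadic cube of side $\ell(R)$ that contains $Q^\dagger$. Define
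\begin{equation}\label{JQR}
J_{QR}=\eta_Q\,q_{QR}\,\min\{1,\kappa_R/\theta_{P_{QR}}\}^{p-1},
\end{equation}
where the last factor is omitted if $R=\infty$. For all other pairs put $J_{QR}=0$. This completes the definition \eqref{J}.

The next lemma is all that we need to know about the size of $q_{QR}$. Write
\[
\Theta_{QR}=\sum\{\theta_P:P\supset Q^\dagger,\ \ell(P)\le\ell(R)\}.
\]
Sums over $R$ are restricted from now on to indices with $q_{QR}>0$.

\begin{lemma}\label{l:q}
For $Q\in\A$ we have $\sum_Rq_{QR}\,e^{2\lambda\Theta_{QR}}\le C$ and $q_{QR}\le C\kappa_R\,e^{-2\lambda\Theta_{QR}}$.
\end{lemma}

\begin{proof}
Let $Q\in\D_k$. Put $m_R=\max_{3Q}\psi_R$, $\beta_i=\sum_{R\in\D_i}m_R$, and $\Phi_j=\sum_{k<i<j}\beta_i$. For each $i\ge k$ only boundedly many $R\in\D_i$ have $m_R>0$, and these satisfy $\psi_R\ge m_R-C2^{k-i}$ on $3Q$. Therefore
\[
q_{QR}\le Cm_Re^{-\Phi_j}\quad\text{if }\ell(R)=2^j,\ k\le j\le\infty .
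\]

Suppose that $q_{QR}>0$, and take $x\in3Q$ with $\pi_R(x)>0$. For $k<i<j$, the ancestor $P_i\in\D_i$ of $Q^\dagger$ satisfies $x\in15P_i$. If $P_i$ is marked, then \eqref{kill} gives $\tau_{P_i}\le\beta_i$, and it gives $\tau_{P_i}<1$ because $s_R(x)>0$. Unmarked cubes also have $\tau<1$. Hence $\tau_{P_i}=\Lambda\theta_{P_i}$ for all these $i$, and Lemma \ref{l:clear} yields $\Lambda(\Theta_{QR}-2)\le1+2\Phi_j$. Since $\Lambda\ge8\lambda$,
\[
q_{QR}\,e^{2\lambda\Theta_{QR}}\le Cm_Re^{-\Phi_j/2}.
\]
Both claims follow, because $m_R\le\kappa_R$, and $\sum_{j\ge k}\beta_je^{-\Phi_j/2}\le C$ by \eqref{expsum} and the bound $\beta_j\le C$.
\end{proof}

\section{Traces in general domains}\label{s:traces}

\subsection{The case $m=1$}

We begin with an estimate for an arbitrary density $g$. Put $\delta_{QR}=\|d_g(\gamma_Q,\gamma_R)\|_p$, where the two curves are independent, and put $b_\infty=0$.

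\begin{proposition}\label{p:main}
For every density $g$,
\[
\sum_{Q\in\A}\eta_Qb_Q^p+\sum_{Q,R}J_{QR}\,(b_Q+\delta_{QR})^p\le C\|g\|_{L^p}^p .
\]
\end{proposition}

\begin{proof}
Since $\kappa_Q\le\Lambda\theta_{Q^\dagger}$, the bound for the first sum follows from Lemma \ref{l:descent}, Lemma \ref{l:clear} and \eqref{G}. We treat the second sum in three steps.

\textbf{Step 1 -- Row and column sums:} We have $\eta_Q\le Cc_{Q^\dagger}\theta_{Q^\dagger}$, so \eqref{up} gives, for every $P\in\D$,
\begin{equation}\label{up2}
\sum_{Q\in\A:\ Q^\dagger\subset P}\eta_Q\,e^{-\lambda\Theta(Q^\dagger,P)}\le Cw_P\theta_P^{p-1}.
\end{equation}
Fix $R\ne\infty$. If $q_{QR}>0$ then $3Q$ meets $3R$, so $P_{QR}$ takes boundedly many values $P$. For each of them, Lemma \ref{l:q} gives $J_{QR}\le C\kappa_R^p\theta_P^{1-p}\eta_Qe^{-\lambda\Theta(Q^\dagger,P)}$. By \eqref{up2}, and by Lemma \ref{l:q} again,
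\begin{equation}\label{rowcol}
\sum_QJ_{QR}\le C\eta_R\quad(R\ne\infty),\qquad\sum_RJ_{QR}\le C\eta_Q .
\end{equation}

\textbf{Step 2 -- Joining two curves:} Let $q_{QR}>0$, and take $x\in3Q$ with $\pi_R(x)>0$. Suppose first that $R\ne\infty$. By Lemma \ref{l:pi}, the cube $Q$, the cubes $P_i(x)$ of intermediate size, and the cube $R$ form a ladder. Its curve joins the initial points of $\gamma_Q$ and $\gamma_R$. Each cube of the ladder lies within a bounded number of side lengths of the ancestor of $Q^\dagger$ of the same size. So \eqref{ladder} and \eqref{abel} give
\begin{equation}\label{delta}
\delta_{QR}\le C\Big(b_Q+b_R+\sum_{P\supset Q^\dagger,\ \ell(P)\le\ell(R)}a_P\Big).
\end{equation}
If $R=\infty$, use the ladder that passes from $Q$ through the cubes $P_i(x)$ to $P_n(x_0)$, and let $n\to\infty$. Since $p<N$, we have $\ell(P)G_P\to0$ as $\ell(P)\to\infty$. The $g$-length of the tail of $\gamma_\infty$ also tends to zero, so \eqref{delta} holds in this case too.

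\textbf{Step 3 -- Summation:} The terms $b_Q$ and $b_R$ are handled by \eqref{rowcol}. For the last term in \eqref{delta}, H\"older's inequality gives $(\sum a_P)^p\le\Theta_{QR}^{p-1}\sum a_P^p\theta_P^{1-p}$. For $P\supset Q^\dagger$, Lemma \ref{l:q} gives
\[
\sum_{R:\ \ell(R)\ge\ell(P)}q_{QR}\Theta_{QR}^{p-1}\le Ce^{-\lambda\Theta(Q^\dagger,P)}.
\]
By \eqref{up2} and \eqref{a}, the contribution of this term is therefore at most
\[
C\sum_{P:\ \theta_P>0}a_P^p\theta_P^{1-p}\sum_{Q^\dagger\subset P}\eta_Qe^{-\lambda\Theta(Q^\dagger,P)}\le C\sum_Pw_Pa_P^p\le C\|g\|_{L^p}^p .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:trace}]
For each density $g$, the curves $\gamma_Q$ and $\gamma_\infty$ have finite $g$-length almost surely. This proves the first item. For the second, apply \eqref{upper} and Proposition \ref{p:main} to $g=|\nabla u|+tg_0$ and let $t\to0$.

Let $\Omega$ be bounded. Lemma \ref{l:closed} shows that $\Tr$ vanishes on $W^{1,p}_0(\Omega)$. Conversely, let $\Tr u=0$. Then the extension of $u$ by zero has $|\nabla u|$ as a $p$-weak upper gradient in $\R^N$, and it vanishes everywhere on $E$. Bounded functions with these two properties belong to $W^{1,p}_0(\Omega)$; see \cite[Chapter 5]{BB}. This applies to the truncations of $u$, which converge to $u$ in $W^{1,p}(\Omega)$ by the Poincar\'e inequality for $W^{1,p}_0(\Omega)$.
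\end{proof}

To study the lifting we differentiate $\pi_Q$. For $Q\prec R$ put
\[
V_{QR}=\frac{\pi_R}{1-\psi_Q}\nabla\psi_Q\quad\text{on }\Omega\cap\{0<\psi_Q<1\},
\]
and $V_{QR}=0$ elsewhere. If $V_{QR}(x)\ne0$, then $x\in3Q$, $s_Q(x)>0$ and $Q\in\A$. The gradient $\nabla\psi_Q$ vanishes where $\psi_Q\in\{0,1\}$, and $\sum_{R\succ Q}\pi_R=s_Q(1-\psi_Q)$. Hence the product rule gives
\begin{equation}\label{grad}
\nabla\pi_Q=\sum_{R\succ Q}V_{QR}-\sum_{R\prec Q}V_{RQ},\qquad\sum_R|V_{QR}|\le|\nabla\psi_Q| .
\end{equation}

\begin{lemma}\label{l:out}
For all numbers $x_{QR}\ge0$,
\[
\Big\|\sum_{Q\prec R}x_{QR}|V_{QR}|\Big\|_{L^p}^p\le C\sum_{Q,R}J_{QR}\,x_{QR}^p .
\]
\end{lemma}

\begin{proof}
We have $|V_{QR}|\le C\kappa_Q\ell(Q)^{-1}q_{QR}\one_{3Q}$. By Lemma \ref{l:clear}, the left side is at most $C\sum_Q\eta_Q(\sum_Rq_{QR}x_{QR})^p$. H\"older's inequality and \eqref{JQR} give
\[
\eta_Q\Big(\sum_Rq_{QR}x_{QR}\Big)^p\le\Big(\sum_RJ_{QR}x_{QR}^p\Big)\Big(\sum_Rq_{QR}+\sum_{R\ne\infty}q_{QR}\frac{\theta_{P_{QR}}}{\kappa_R}\Big)^{p-1}.
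\]
There are boundedly many relevant $R$ of each size. By Lemma \ref{l:q} and \eqref{expsum}, the last bracket is at most $C+C\sum_{P\supset Q^\dagger}\theta_Pe^{-\Theta(Q^\dagger,P)}\le C$.
\end{proof}

Next we show that $\omega_x$ concentrates at the right place as $x$ approaches the boundary.

\begin{proposition}\label{p:conc}
Let $g$ be a density. For almost every $\gamma\in\Gamma$,
\[
\liminf_{t\to1}\int_\Gamma d_g(\gamma,\gamma')\,d\omega_{\gamma(t)}(\gamma')=0 .
\]
\end{proposition}

\begin{proof}
Put $h_Q=\int d_g(\cdot,\gamma')\,d\mu_Q(\gamma')$. This function is defined on points and on curves of finite $g$-length.

\textbf{Step 1 -- An auxiliary density:} We claim that $\sum_Q|\nabla\pi_Q|h_Q\le Z$ in $\Omega$ for some density $Z$. Let $Q\in\D_k$ and $V_{QR}(x)\ne0$. Then $Q,P_{k-1}(x),P_{k-2}(x),\dots$ is a ladder whose curve converges to $x$. By \eqref{ladder} and \eqref{abel},
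\[
h_Q(x)\le Cb_Q+C\sum_{i<k}a_{P_i(x)},\qquad\text{and also}\qquad h_R(x)\le h_Q(x)+\delta_{QR}.
\]
By \eqref{a}, we have $\sum_k2^{-k}\sum_{i<k}a_{P_i(x)}\le g^*(x)$. So \eqref{grad} gives
\[
\sum_Q|\nabla\pi_Q|h_Q\le\sum_{Q\prec R}|V_{QR}|(h_Q+h_R)\le C\sum_{Q\prec R}(b_Q+\delta_{QR})|V_{QR}|+Cg^*=:Z .
\]
By Lemma \ref{l:out} and Proposition \ref{p:main}, $Z\in L^p$.

\textbf{Step 2 -- Integration along a curve:} Let $\gamma$ have finite $(g+Z)$-length, and put $\zeta(t)=\int_{\gamma|[t,1)}g\,ds$. Then $h_Q(\gamma)-\zeta(t)\le h_Q$ at every point of $\gamma|[t,1)$. Let $\mathcal I$ be the set of indices $Q$ for which $\pi_Q(\gamma(t))\to0$. For these indices $\pi_Q(\gamma(t))\le\int_{\gamma|[t,1)}|\nabla\pi_Q|\,ds$. Hence
\[
\sum_{Q\in\mathcal I}\pi_Q(\gamma(t))\,h_Q(\gamma)\le\zeta(t)+\int_{\gamma|[t,1)}Z\,ds\longrightarrow0 .
\]
For almost every $\gamma\in\Gamma_{\partial\Omega}$, all indices belong to $\mathcal I$ by Lemma \ref{l:pi}. This proves the proposition for such curves.

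\textbf{Step 3 -- Curves tending to infinity:} If $\gamma(1)=\infty$, then $\mathcal I\supset\D$, and we may assume that $p<N$. If $\pi_\infty(x)>0$, then all the cubes $P_k(x)$ are clear. Joining $x$ to the tail of $\gamma_\infty$ through them and using \eqref{G}, we get
\[
h_\infty(x)\le C\sum_k2^k\min\{g^*(x),2^{-kN/p}\|g\|_{L^p}\}\le C\|g\|_{L^p}^{p/N}g^*(x)^{1-p/N}.
\]
The curve $\gamma$ has infinite length and finite $g^*$-length, so $\liminf_{t\to1}g^*(\gamma(t))=0$. Therefore the remaining term $\pi_\infty(\gamma(t))h_\infty(\gamma)$ has lower limit zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lift}]
Suppose first that $f$ is bounded, and put $f_Q=\int f\,d\mu_Q$. By \eqref{grad}, the function $Hf=\sum_Q\pi_Qf_Q$ is locally Lipschitz and
\[
\nabla Hf=\sum_{Q\prec R}(f_Q-f_R)V_{QR}.
\]
Lemma \ref{l:out} and Jensen's inequality give $\|\nabla Hf\|_{L^p}\le C|f|_J$. In particular, $Hf$ has a trace.

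By Lemma \ref{l:cont}, there is a density $g$ such that $f$ is $d_g$-continuous on the curves of finite $g$-length. These curves carry every $\omega_x$. By Proposition \ref{p:conc} and Chebyshev's inequality, for almost every $\gamma$ there are $t_n\to1$ with $Hf(\gamma(t_n))\to f(\gamma)$. Hence $\Tr Hf=f$.

For general $f$, let $f_n$ be its truncation at the levels $\pm n$. Then $|f-f_n|_J\to0$ by dominated convergence, so $\nabla Hf_n$ converges in $L^p$. By Lemma \ref{l:closed}, a subsequence of $Hf_n$ converges almost everywhere to some $u$ with $\Tr u=f$ and $\|\nabla u\|_{L^p}\le C|f|_J$. The same argument applied to the absolute value of $f$, together with monotone convergence, shows that $\int|f|\,d\omega_x<\infty$ for almost every $x$. Consequently $u=Hf$.
\end{proof}

\subsection{Spaces of higher order}\label{s:higher}

We now assume \eqref{thick} and let constants depend also on $m$, $s$ and $A$. The \emph{Whitney cubes} are the maximal dyadic cubes with $9Q\subset\Omega$. They tile $\Omega$, the cube $19Q$ meets $E$, and the sides of touching cubes differ by a factor of at most $2$.

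By \eqref{thick} and Lemma \ref{l:cap}, each Whitney cube $Q$ has a dyadic cube $Q^\dagger\subset CQ$ of the same size with $\theta_{Q^\dagger}\ge1/C$. In this subsection $\mu_Q$ is the law of the descent from $K_Q=Q$ through $Q^\dagger$. Since Whitney cubes do not overlap, Lemma \ref{l:descent} and \eqref{G} give
\begin{equation}\label{whitney}
\sum_Qw_Qb_Q^p\le C\|g\|_{L^p}^p .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:higher}]
\textbf{Step 1 -- The trace estimate:} Let $g=|\nabla^mu|+tg_0$, where $g_0$ is given by Fuglede's theorem for all the derivatives of order less than $m$. Let $T_xu$ be the Taylor polynomial of degree $m-1$ at $x$. Along a curve $\sigma$ of finite $g$-length, the lower order terms cancel when we differentiate:
\[
\frac d{ds}T_{\sigma(s)}u(y)=\sum_{|\alpha|=m-1}\big(\nabla\partial^\alpha u(\sigma(s))\cdot\sigma'(s)\big)\frac{(y-\sigma(s))^\alpha}{\alpha!}.
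\]
Hence $f=\Tr_mu$ exists almost everywhere on $\Gamma_{\partial\Omega}$. Moreover, along a curve in $\Omega\cap CQ$, the Taylor polynomial changes on $Q$ by at most $C\ell(Q)^{m-1}\int g\,ds$.

If $Q\sim R$, the segment between the initial points of $\gamma_Q$ and $\gamma_R$ lies in $5Q\subset\Omega$. Lemma \ref{l:segment} therefore gives
\[
\big\|\max_Q|T_{\gamma_Q}f-T_{\gamma_R}f|\big\|_p\le C\ell(Q)^{m-1}(b_Q+b_R)
\]
for independent curves. Sum the $p$th powers using \eqref{whitney}, and let $t\to0$.

\textbf{Step 2 -- The lifting:} Given $f$, define $o_Q\ge0$ by letting $|Q|o_Q^p$ be the sum of the terms of $|f|_m^p$ with first index $Q$. The term $R=Q$ and Fubini's theorem show that the polynomial $T_Q=\int T_\gamma f\,d\mu_Q(\gamma)$ is well defined. Let $(\varphi_Q)$ be a Whitney partition of unity with $\varphi_Q$ supported in $\frac32Q$, and put $u=\sum\varphi_QT_Q$. Leibniz's rule and the equivalence of norms on polynomials give
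\begin{equation}\label{jet}
\big\|\partial^\alpha u(x)-\partial^\alpha T_{\gamma_Q}f(x)\big\|_p\le C\ell(Q)^{m-|\alpha|}o_Q\qquad(x\in Q,\ |\alpha|\le m).
\end{equation}
For $|\alpha|=m$ this yields $\|\nabla^mu\|_{L^p}\le C|f|_m$.

\textbf{Step 3 -- Boundary values:} By Lemma \ref{l:cont}, choose a density $g$ for which every $f_\alpha$ is $d_g$-continuous. For $x\in Q$, polar coordinates show that the mean over $z\in Q$ of $\int_{[x,z]}g\,ds$ is at most $C\ell(Q)g^*(x)$. Hence $\mathbf E\,d_g(x,\gamma_Q)\le b_Q+C\ell(Q)g^*(x)$. By \eqref{whitney},
\[
Z=g^*+\sum_Q\big(o_Q+b_Q/\ell(Q)\big)\one_Q
\]
is a density.

Let $\gamma\in\Gamma_{\partial\Omega}$ have finite $(g+Z)$-length. Since $\int_\gamma ds/d(x)=\infty$, there are $t_n\to1$ such that the points $x_n=\gamma(t_n)$ and Whitney cubes $Q_n\ni x_n$ satisfy $\ell(Q_n)Z(x_n)\to0$. Then $d_g(\gamma,\gamma_{Q_n})\to0$ in probability, and $|x_n-\gamma_{Q_n}(1)|\le C\ell(Q_n)\to0$. So $\partial^\alpha T_{\gamma_{Q_n}}f(x_n)\to f_\alpha(\gamma)$ in probability for $|\alpha|<m$. By \eqref{jet}, $\partial^\alpha u(x_n)\to f_\alpha(\gamma)$. As $\Tr_mu$ exists by Step 1, it equals $f$.
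\end{proof}

\section{Traces on part of the boundary}\label{s:part}

In this section we prove Theorem \ref{t:part}. We may assume that $\Gamma_D$ is not negligible. Let
\[
X=\{\nabla u:u\in\W\},\qquad Y=\{\nabla u:u\in\W,\ \Tr_Du=0\}.
\]
These are closed subspaces of $L^p$, the second by Lemma \ref{l:closed}. Each element of $Y$ has exactly one primitive with zero trace on $D$. Consequently, $\Tr_D$ has a bounded linear right inverse if there is a bounded linear map $L:X\to X$ with
\begin{equation}\label{L}
L|_Y=0,\qquad L\xi-\xi\in Y\quad\text{for all }\xi .
\end{equation}
For $p=2$ the orthogonal projection onto $Y^\perp$ is such a map.

We will use the following minimax principle, which is a consequence of the separation theorem in $\R^n$.

\smallskip
\noindent\textbf{(M)} \emph{Let $r_1,\dots,r_n$ be nonnegative convex functions on a convex set. If for all positive $t_i$ there is a point at which $\sum t_ir_i\le\sum t_i$, then there is a point at which $\max r_i<2$.}

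\subsection{The case $N=2$}

Lee and Naor \cite{LN} proved that there is an absolute constant $C_0$ with the following property. If $S$ is a subset of a finite planar graph with positive edge lengths, equipped with the path metric, then every $1$-Lipschitz map from $S$ into a Banach space has a $C_0$-Lipschitz extension to any metric space containing $S$.

\begin{lemma}\label{l:planar}
Let $N=2$ and $u=(u_1,\dots,u_n)\in\W^n$. Suppose that $\Tr_Du$ takes values in a linear subspace $Z\subset\R^n$. Then there is $v\in\W^n$, with values in $Z$, such that $\Tr_Dv=\Tr_Du$ and
\[
\sum_i\|\nabla v_i\|_{L^p}^p\le C\sum_i\|\nabla u_i\|_{L^p}^p .
\]
\end{lemma}

\begin{proof}
We may assume that $u$ is not constant. We may also assume that it is smooth. Indeed, the Meyers--Serrin approximation changes $u$ by a $W^{1,p}$-convergent sum of compactly supported functions, and such a sum has zero trace. Choose a positive continuous function $\rho\ge(\sum|\nabla u_i|^p)^{1/p}$ on $\Omega$ with $\int\rho^p\le2\sum\|\nabla u_i\|_{L^p}^p$. Then $u$ extends to a $1$-Lipschitz map from the completion $\hat\Omega$ of $(\Omega,d_\rho)$ into $\ell_p^n$. Let $S\subset\hat\Omega$ be the preimage of $Z$.

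Each finite subset of $\hat\Omega$ embeds with distortion at most $2$ in a planar graph. To see this, approximate its points by points of $\Omega$ and join them by nearly shortest polygonal curves. Realize the graph isometrically in $\ell^\infty$, extend the embedding coordinatewise to a map $\hat\Omega\to\ell^\infty$, and apply the theorem of Lee and Naor. It follows that the restriction of $u$ to any finite subset of $S$ has a $2C_0$-Lipschitz extension $\hat\Omega\to Z$.

By separability and the Arzel\`a--Ascoli theorem, $u|_S$ has such an extension $v$. Then $\sum|\nabla v_i|^p\le C\rho^p$. Almost every curve in $\Gamma_D$ converges in $\hat\Omega$ to a point of $S$, so $\Tr_Dv=\Tr_Du$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:part} for $N=2$]
Choose primitives of the elements of $X$ linearly, in such a way that the elements of $Y$ receive primitives with zero trace on $D$. Let $X_0\subset X$ be finite dimensional, and let $\xi_1,\dots,\xi_n$ be a $\frac12$-net in its unit sphere. Given $t_i>0$, let $u_i$ be the primitive of $t_i^{1/p}\xi_i$. Let $Z\subset\R^n$ be the annihilator of $\{z:\sum z_i\nabla u_i\in Y\}$. Then $\Tr_Du$ takes values in $Z$.

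Take $v$ from Lemma \ref{l:planar}. Because $v$ takes values in $Z$, the rule $L\nabla u_i=\nabla v_i$ defines a linear map $L:X_0\to X$ that satisfies \eqref{L} on $X_0$. Moreover $\sum t_i\|L\xi_i\|^p\le C\sum t_i$.

The maps that satisfy \eqref{L} on $X_0$ form a convex set. By (M), one of them has $\|L\xi_i\|^p\le2C$ for all $i$, so its norm is at most $2(2C)^{1/p}$. The space $X$ is reflexive and $Y$ is weakly closed. A pointwise weak limit along an ultrafilter that refines the inclusion order on the subspaces $X_0$ therefore gives the required map on $X$.
\end{proof}

\subsection{The case $N\ge3$, $p\ne2$}

A \emph{network} consists of finite sets $V\supset T$, a point $o\in T$, and positive weights $t_{xy}$ on the unordered pairs of distinct points of $V$. Its energy is $\mathcal E(h)=\sum t_{xy}|h(x)-h(y)|^p$. Call it \emph{$n$-good} if there is a linear operator $L$ that extends functions vanishing at $o$ from $T$ to $V$ and satisfies $\mathcal E(L(h|_T))\le n^p\mathcal E(h)$ whenever $h(o)=0$.

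\begin{lemma}\label{l:network}
If $p\ne2$, then for every $n$ there is a network that is not $n$-good.
\end{lemma}

\begin{proof}
Suppose that all networks are $n$-good, and let $Z$ be a subspace of $\ell_p^k$. Take a finite set $V\subset\ell_p^k$ containing $o=0$, and put $T=V\cap Z$. For any weights, apply $L$ to the coordinate functions. This gives a map $\Phi:V\to Z$ that fixes $T$ and satisfies
\[
\sum t_{xy}\|\Phi(x)-\Phi(y)\|^p\le n^p\sum t_{xy}\|x-y\|^p .
\]
By (M), some map $V\to Z$ that fixes $T$ is $2n$-Lipschitz. Letting $V$ exhaust a set that is dense in both $\ell_p^k$ and $Z$, we obtain a $2n$-Lipschitz retraction onto $Z$.

By a theorem of Lindenstrauss \cite{Li}, a Lipschitz retraction onto a finite dimensional subspace yields a linear projection whose norm is at most the Lipschitz constant. But for $p\ne2$ the projection constants of the subspaces of $\ell_p^k$ are unbounded as $k\to\infty$ \cite{Mu}. This is a contradiction.
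\end{proof}

\begin{proof}[Proof of Theorem \ref{t:part} for $N\ge3$ and $p\ne2$]
\textbf{Step 1 -- Thickening a network:} Place $V$ in general position in $\R^N$, so that the segments $[x,y]$ meet only at common endpoints. Surround the vertices by small disjoint balls $B_x$, each meeting only the segments that end at its center. Surround $[x,y]$ by a cylinder with cross section of area $\delta t_{xy}|x-y|^{p-1}$, where $\delta$ is small. Let $U$ be the union of the balls and cylinders. On each $\partial B_x$ fix an open cap $D_x$ away from the cylinders.

Given $h:V\to\R$, let $\iota h$ equal $h(x)$ on $B_x$ and on the adjacent third of each cylinder, and let it be affine on the middle thirds. Given $u\in\dot W^{1,p}(U)$, let $\bar u(x)$ be the mean of its classical trace over $D_x$. We claim that for small $\delta$,
\begin{equation}\label{tube}
\int_U|\nabla\iota h|^p=3^{p-1}\delta\,\mathcal E(h),\qquad\delta\,\mathcal E(\bar u)\le2^p\int_U|\nabla u|^p .
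\end{equation}

The identity is a computation. For the inequality, cut each cylinder by two cross sections, placed halfway between the centers and the boundaries of its two balls. The pieces between the cuts are disjoint when $\delta$ is small. Let $m_1,m_2$ be the means of $u$ over the two cuts. By H\"older's inequality, $\delta t_{xy}|m_1-m_2|^p$ is at most the energy of $u$ in the piece. Traces of $W^{1,p}(B_x)$ on a hyperplane section belong to $L^q$ for some $q>p$. Hence the mean over a cut in $B_x$ differs from $\bar u(x)$ by $O(\delta^{-1/q})\|\nabla u\|_{L^p(B_x)}$. Since $\delta^{1/p-1/q}\to0$, Minkowski's inequality gives \eqref{tube}.

\textbf{Step 2 -- The domain:} For each $n$, thicken a network that is not $n$-good. Scaling multiplies the integrals in \eqref{tube} by a common factor, so we may place the resulting sets $U_n$ in disjoint balls with bounded union. Connect the ball $B_o$ of each $U_n$ to one fixed ball by a tube that avoids the caps and the rest of the construction. Let $\Omega$ be the resulting bounded domain. Let $D$ be the union of the caps $D_x$, $x\in T$, of all the networks.

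Suppose that $\Tr_D$ has a linear right inverse $\mathcal L$ of norm $C_1$. Let $h$ be a function on the $n$th network with $h(o)=0$, and extend $\iota h$ by zero to $\Omega$. Then $\Tr_D\iota h$ depends only on $h|_T$, and so does $u=\mathcal L\Tr_D\iota h$. Radial segments show that $u$ and $\iota h$ have the same classical trace on $D$. Thus $L(h|_T)=\bar u$ defines a linear extension operator. By \eqref{tube}, the network is $6C_1$-good. This is false for $n\ge6C_1$.
\end{proof}

\section{Applications}\label{s:app}

\subsection{The Dirichlet problem}

\begin{proof}[Proof of Theorem \ref{t:dirichlet}]
Necessity and the lower bound follow from Theorem \ref{t:trace}. Let $|f|_J<\infty$. The set $\{\nabla u:u\in\W,\ \Tr u=f\}$ is convex. It is nonempty by Theorem \ref{t:lift} and closed in $L^p$ by Lemma \ref{l:closed}. It therefore has a unique element $\nabla u$ of least norm, and $\|\nabla u\|_{L^p}\le\|\nabla Hf\|_{L^p}\le C|f|_J$. Functions in $C_c^\infty(\Omega)$ have zero trace, so $u$ is a weak solution.
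\end{proof}

Theorems \ref{t:trace} and \ref{t:lift} also allow one to pass linearly to zero boundary data.

\begin{corollary}
For every bounded domain $\Omega$ and every $1<p<\infty$, the map $u\mapsto u-H\Tr u$ is a linear projection of $\W$ onto $W^{1,p}_0(\Omega)$. Its norm with respect to $\|\nabla u\|_{L^p}$ is at most $C(N,p)$. In particular, $W^{1,p}_0(\Omega)$ is complemented in $W^{1,p}(\Omega)$.
\end{corollary}

\subsection{The Neumann problem}

The admissible Neumann data are the nonlocal divergences associated with $J$.

\begin{corollary}
Let $\Psi$ be a linear functional on $\Tr(\W)$. There is $u\in\W$ such that
\[
\int_\Omega|\nabla u|^{p-2}\nabla u\cdot\nabla v\,dx=\Psi(\Tr v)\quad\text{for all }v\in\W
\]
if and only if there is $h\in L^{p'}(J)$ such that
\[
\Psi(f)=\int_\Gamma\int_\Gamma\big(f(\gamma)-f(\gamma')\big)h(\gamma,\gamma')\,dJ(\gamma,\gamma')\quad\text{for all }f\in\Tr(\W).
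\]
\end{corollary}

\begin{proof}
If $u$ exists, then testing with $v=Hf$ gives $|\Psi(f)|\le C\|\nabla u\|_{L^p}^{p-1}|f|_J$. The Hahn--Banach theorem in $L^p(J)$ provides $h$. Conversely, if $h$ exists, then Theorem \ref{t:trace} shows that $\nabla v\mapsto\Psi(\Tr v)$ is a bounded functional on the reflexive space $X$ of gradients. A minimizer of $\frac1p\|\nabla v\|_{L^p}^p-\Psi(\Tr v)$ solves the problem.
\end{proof}

\end{document}
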